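# The abc conjecture implies the Frey–Mazur conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two elliptic curves over a number field with isomorphic $N$-torsion are isogenous once $N$ exceeds a bound depending only on the degree of the field and on their Szpiro ratios. Hence the generalized Szpiro conjecture, with any exponent, implies the Frey–Mazur conjecture for all large integers $N$. The same proof applies to Serre's uniformity question.

## 1. Introduction

The surface $X_\simeq(N)$ studied by Carlton [Ca] parametrizes pairs of elliptic curves with an isomorphism between their $N$-torsion groups. The main problem about these surfaces goes back to Mazur [Ma]; see also [Da, Fr].

**Frey–Mazur conjecture.** For every number field $K$ there is a constant $C_K$ such that elliptic curves $E_1,E_2$ over $K$ are $K$-isogenous whenever $E_1[N]\simeq E_2[N]$ as Galois modules for some $N>C_K$.

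Let $[K:\mathbf Q]=D$, and let $E/K$ have invariant $j\ne0,1728$. Say that a prime $v\nmid6$ of $K$ has

- *type $\infty$* if $\operatorname{ord}_vj<0$;
- *type 3* if $\operatorname{ord}_vj$ is positive and prime to 3;
- *type 2* if $\operatorname{ord}_v(j-1728)$ is positive and odd.

Give $v$ the *weight* $D^{-1}\log\mathrm Nv$, and let $n(E)$ be the total weight of these primes. With $h$ the absolute logarithmic height, define the *Szpiro ratio*
$$\sigma(E)=\max\Bigl(1,\frac{h(j)}{1+n(E)}\Bigr).$$
Put $\sigma(E)=1$ if $j=0$ or $1728$. Theorems A, B and C below are unconditional.

**Theorem A.** For all $D,\sigma\ge1$ there is a constant $C(D,\sigma)$ with the following property. Let $E_1,E_2$ be elliptic curves over a field $K$ of degree $D$, with $\sigma(E_i)\le\sigma$. If $E_1[N]\simeq E_2[N]$ for some integer $N>C(D,\sigma)$, then $E_1$ and $E_2$ are $K$-isogenous.

**Theorem B.** There is an absolute constant $q_0$ such that, for $E/K$ without complex multiplication, the Galois image on $E[p]$ contains $\mathrm{SL}_2(\mathbf F_p)$ for every prime
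$$p>\max\bigl(q_0,\ \exp(\log^4(D\sigma(E)))\bigr).$$

The weak generalized Szpiro conjecture over $K$, or Frey's height conjecture, asserts that $h(j(E))\le c_K(1+\log\mathrm N\mathfrak f_E)$, where $\mathfrak f_E$ is the conductor. Over $\mathbf Q$ it follows from abc [BG, §12.5].

**Corollary.** The height conjecture over $K$ implies the Frey–Mazur conjecture and Serre's uniformity conjecture over $K$. In particular, abc implies both over $\mathbf Q$.

**Theorem C.** Let $q$ be the largest prime power dividing $N$. An irreducible curve on $X_\simeq(N)$ along which the two elliptic curves are non-isotrivial and not geometrically isogenous has geometric genus at least $q^{1/2-o(1)}$.

### Previous work

Over number fields, the known bounds for $N$ grow polynomially with the heights of the curves (Masser–Wüstholz [MW], Gaudron–Rémond [GR1, GR2]). Frey's deduction from the height conjecture fixes one of the two curves [Fr]. I know of no earlier deduction of the uniform statement from abc. Theorem A is the main new result.

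Over complex function fields, Bakker and Tsimerman [BT] proved the conjecture for prime $N$, uniformly in the gonality. Sajadi [Sa] treats semistable curves over function fields, for all $N$ prime to the characteristic. Theorem C gives a power lower bound for the genus, allows composite $N$, and needs no semistability.

For Serre's question over $\mathbf Q$, the work of Serre, Mazur and Bilu–Parent [Se, Ma, BP] leaves the non-split Cartan case. Turcas [Tu] deduces uniformity from the Bombieri–Lang conjecture. He also reports a preprint of Hamada proposing a deduction over $\mathbf Q$ from a form of abc, and an announcement by Alpöge, without proofs, of results including Vojta's conjecture and Serre's uniformity. I have not seen these and do not use them. I claim no priority for the application to Serre's question.

### Method

As in [BP], we compare two bounds for the height $h$ of a counterexample of prime power level $q$. Suppose $D$ and $\sigma$ are bounded. The period theorem gives $h\gg q$. On the other hand, there are many bad primes, as in Hindry–Silverman [HS], and at these the point reduces to singular points of the surface. Modular forms vanishing at the singular points then give $h\ll q\log q$.

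We close the gap by also imposing vanishing at Hecke translates, with weights suggested by the resonance method [So, Mi]. The necessary zero estimate rests on multiplicity bounds at the singular points. Bounds of this kind were proved analytically in [BT]. Here they come from the Hecke action on the Néron–Severi group.

## 2. The surface

Throughout, $q$ is a power of a prime $p$ and exceeds an absolute constant. Implied constants are absolute, and $o(1)\to0$ as $q\to\infty$, uniformly in all other data. Let $M$ be the product of the primes $\ell\ne p$ with $\ell\equiv1\pmod{12}$ and $\ell\le(\log q)^{9/10}$. Put
$$\Theta=\exp((\log q)^{1/4}),\qquad A=\lceil8\Theta\rceil,\qquad\xi=M^4 .$$
All these numbers are $q^{o(1)}$, and $M$ exceeds any fixed power of $\Theta$.

Let $X(N)/\mathbf Q$ be the compactified moduli curve of elliptic curves with a basis of the $N$-torsion. Put
$$X=X(q)/(\mathbf Z/q)^\times,\qquad G=\mathrm{GL}_2(\mathbf Z/q)/(\mathbf Z/q)^\times .$$
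Then $|G|\asymp q^3$. The map $j:X\to\mathbf P^1$ is a $G$-cover with ramification indices $2,3,q$ over $J_2=1728$, $J_3=0$, $\infty$. We write points of
$$X(\mathbf C)=\mathrm{SL}_2(\mathbf Z)\backslash(\mathfrak H^*\times G)$$
as $[\tau,g]$, with $G$ acting on the right. There are two or four components, each of degree $n_0\asymp q^3$ over $\mathbf P^1$.

For $p\nmid m$, let $T_m$ be the correspondence given by cyclic $m$-isogenies. Its degree is $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)$. It sends $[\tau,g]$ to the points $[\alpha\tau,\alpha g]$, with $\alpha$ a primitive integer matrix of determinant $m$. It is symmetric, commutes with $G$, and preserves components when $m$ is a square. For primes $\ell\ne p$,
$$T_\ell^2=T_{\ell^2}+\ell+1,\qquad T_{\ell^2}^2=T_{\ell^4}+(\ell-1)T_{\ell^2}+\ell(\ell+1).\tag{1}$$

Let $G$ act diagonally on $S=X\times X$. For $q\mid N$, the surface $X_\simeq(N)$ is a finite cover of $S/G$.

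For $e=2,3$, let $\Sigma_e\subset S$ consist of the pairs of points over $J_e$ with the same stabilizer. Let $\Sigma_\infty$ consist of the pairs of cusps fixed by an element of $G$ that multiplies the two local parameters $e^{2\pi i\tau/q}$ by $\zeta^{a_1}$ and $\zeta^{a_2}$, where $\zeta$ is a primitive $q$-th root of unity and $1\le a_i\le A$. Put
$$\Sigma=\Sigma_2\cup\Sigma_3\cup\Sigma_\infty,\qquad\Sigma^+=\bigcup_{f\mid M}(T_f\times1)\Sigma .$$

**Lemma 1.**

(a) A point of $S$ with non-trivial stabilizer lies in $\Sigma_2\cup\Sigma_3$ or is a pair of cusps.

(b) The set $\Sigma_2\cup\Sigma_3$ has $O(q)$ orbits. The set $\Sigma_\infty$ has at most $2A^4$ orbits, each of size between $|G|/q$ and $A|G|/q$.

(c) Let $r$ be the largest power of $p$ with $r\le2A$. Let $m=\ell\ell'$, where $\ell,\ell'\ne p$ are distinct primes that are $1$ modulo 12 and congruent modulo $r$. Then $(T_m\times T_m)b$ meets the orbit $bG$ for every $b\in\Sigma$.

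*Proof.* An element of order 2 or 3 fixing a cusp is trivial modulo $p$, whereas elliptic elements of $\mathrm{SL}_2(\mathbf Z)$ are non-scalar modulo $p$. This gives (a).

Write $b=([\tau,g],[\tau,\eta g])$. For (c) it suffices to find $\alpha,\alpha'$ of determinant $m$ fixing $\tau$ with $\eta\alpha\eta^{-1}\equiv\alpha'\pmod q$.

Suppose $b\in\Sigma_e$, and let $\gamma$ generate the stabilizer of $\tau$ modulo $\pm1$. Then $\eta\gamma\eta^{-1}\equiv c\gamma^{\pm1}$ with $c^2\equiv1$. The commutant of $\gamma$ is $(\mathbf Z/q)[\gamma]$, so there are $O(q)$ choices of $\eta\in G$. If $e=3$, traces give $c=1$. If $e=2$, then $2c\equiv\pm2$ and $\gamma^{-1}=-\gamma$. Choose $\alpha=x+y\gamma$ of determinant $m$, with $y$ even if $e=2$. Then $\alpha'=x+y\gamma^{\pm1}$ works for a suitable sign.

Suppose $b\in\Sigma_\infty$. With $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\eta=\left(\begin{smallmatrix}x&y\\z&t\end{smallmatrix}\right)$, we have $\eta U^{a_1}\equiv cU^{a_2}\eta$. Traces give $2c\equiv2$, and the lower right entries then give $2a_1z\equiv0$. So $q/r$ divides $z$, and we may normalize $t=1$, $y=0$. Then $c\equiv1+a_1z$ and $a_1x\equiv ca_2$. For each $(a_1,a_2)$ this leaves at most $2A^2$ choices of $\eta$. The stabilizer has order between $q/A$ and $q$. Finally, $\alpha=\alpha'=\operatorname{diag}(\ell,\ell')$ commutes with $\eta$. ∎

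## 3. Curves on the surface and a zero estimate

Let $\lambda=j^*(\infty)$, let $\lambda_1,\lambda_2$ be its pullbacks to $S$, and put $L=\lambda_1+\lambda_2$. The canonical class of $S$ is numerically $(1/6-1/q)L$.

For a divisor $C$, let $C_{\rm f}$ be the projection of its class to the span of the fibre classes. Let $\alpha_C$ be the endomorphism of $H^1(X,\mathbf C)$ that it induces. The Künneth formula gives
$$C\cdot C'=C_{\rm f}\cdot C'_{\rm f}-\operatorname{tr}(\alpha_C\alpha_{C'}^*),\tag{2}$$
where $*$ is the adjoint for the Hodge inner product. We write $\|\cdot\|$ for the Hilbert–Schmidt norm and $m_b(C)$ for the multiplicity of $C$ at $b$.

A *$G$-curve* is the reduced union of the $G$-translates of an irreducible curve. Its *degree* is $d=L\cdot C/|G|$, and $0\le C_{\rm f}^2\ll d^2$. Call it *small* if $d<q^{3/2}$. Call it *special* if its image in $\mathbf P^1\times\mathbf P^1$ is a classical modular curve $\Phi_n=0$. Orbits of fibres have $d\gg q^2$, so they are not small.

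**Lemma 2.** Let $C$ be a small non-special $G$-curve. There is a set of *bad* primes, with product at most $d$, such that $C$ and $(T_m\times T_m)C$ have no common component whenever $m$ has a prime factor that is not bad.

*Proof.* We adapt an argument of Edixhoven [Ed]. Let $\bar C$ be the image of $C$ in the $(j,j)$-plane, and let $V$ be an irreducible component of its preimage in $\mathfrak H^2$. Let $\mathcal G$ be the stabilizer of $V$ in $\mathrm{PSL}_2(\mathbf R)^2$, and put $\Gamma=\mathcal G\cap\mathrm{PSL}_2(\mathbf Z)^2$. The projections $\Gamma_1,\Gamma_2$ have index at most $d$ in $\mathrm{PSL}_2(\mathbf Z)$, since the two projections of $\bar C$ have degree at most $d$.

We claim that $\mathcal G$ is discrete. The $\Gamma_i$ are Zariski dense, so the projections of $\operatorname{Lie}\mathcal G$ and its intersections with the two factors are ideals. It contains neither factor, since $V$ is not a fibre. So if it is non-zero, it is the graph of an automorphism, induced by an isometry $\theta$ of $\mathfrak H$. The only orbit of real dimension less than 3 is then the graph of $\theta$, which must equal $V$. Thus $\theta$ is holomorphic and conjugates $\Gamma_1$ to $\Gamma_2$. Hence $\theta\in\mathrm{PGL}_2^+(\mathbf Q)$ and $C$ is special, a contradiction.

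The quotient by $\Gamma$ of the normalization of $V$ is an algebraic curve, so it has finite hyperbolic area. Therefore $[\mathcal G:\Gamma]<\infty$.

Call $\ell$ bad if $\Gamma_1$ fixes a line in $\mathbf F_\ell^2$. The product of the bad primes is at most the index of $\Gamma_1$.

A common component gives $(\alpha_1,\alpha_2)\in\mathcal G$ with $\alpha_i$ primitive of determinant $m$. Let $\ell\mid m$ be a prime that is not bad. The group $\langle\Gamma_1,\alpha_1\rangle$ contains $\Gamma_1$ with finite index, so it fixes a point of the tree of $\mathrm{PGL}_2(\mathbf Q_\ell)$. But $\Gamma_1$ fixes only the standard vertex, and $\alpha_1$ moves that vertex. ∎

**Proposition 3.** Let $C$ be a $G$-curve that is not both small and special. Then:

1. $\|\alpha_C\|^2\ll q^{3/2}d^2$;
2. $d\ge q^{1/2-o(1)}$;
3. $\sum_{b\in\Sigma^+}m_b(C)^2\le q^{3/2+o(1)}d^2$;
4. $m_b(C)\le q^{-1/4+o(1)}d$ if $b$ has trivial stabilizer.

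*Proof.* Every curve on $S$ has positive geometric genus. So adjunction gives
$$0\le\sum_bm_b(C)(m_b(C)-1)\le C_{\rm f}^2-\|\alpha_C\|^2+|G|d.\tag{3}$$
For a free orbit this yields $m_b(C)\ll1+\sqrt d+q^{-3/2}d$, so part 2 implies part 4. If $C$ is not small, then (3) and $|\Sigma^+|\le q^{4+o(1)}$ give everything.

Assume now that $C$ is small and non-special, and put $\alpha=\alpha_C$. Call a prime *good* if it is neither bad nor equal to $p$.

*Proof of 1.* By Eichler–Shimura theory, the étale $H^1$ of $X$ is a sum of Galois representations $\rho_f$. Here $f$ runs over newforms of weight 2, trivial character and $p$-power level. Decompose $H^1=H_{\rm cm}\oplus H_{\rm nc}$ orthogonally, according to whether $f$ has complex multiplication.

The endomorphism $\alpha$ comes from the Jacobian, so it commutes with an open subgroup of the Galois group. For non-CM $f$, the representation $\rho_f$ is irreducible on every open subgroup [Ri, §4]. So $\alpha$ preserves the decomposition, and it links a non-CM form only to its twists. These twists have order at most two, by comparison of determinants. By (1), $\alpha_{\rm nc}$ therefore commutes with $T_{\ell^2}$ and $T_{\ell^4}$.

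For good $\ell$ and $T\in\{T_{\ell^2},T_{\ell^4}\}$, Lemma 2 and (2) give
$$0\le C\cdot(T\times T)C=(\deg T)^2C_{\rm f}^2-\|T\alpha_{\rm nc}\|^2-\operatorname{tr}(T\alpha_{\rm cm}T\alpha_{\rm cm}^*).\tag{4}$$

The CM fields that occur are ramified only at $p$. There is a good prime $\ell\le q^{1/2+o(1)}$ inert in all of them. For $p=2$, take $\ell\equiv7\pmod8$. For odd $p$ we need a non-residue modulo $p$. Let $\Pi$ be $2p$ times the product of the bad primes. By Pólya–Vinogradov and inclusion–exclusion, the sum of $(n/p)$ over $n\le y$ prime to $\Pi$ is $O(2^{\omega(\Pi)}\sqrt p\log p)$. It has $y\varphi(\Pi)/\Pi+O(2^{\omega(\Pi)})$ terms. So a non-residue occurs for some $y=q^{1/2+o(1)}$, and one of its prime factors will do.

For this $\ell$, the operator $T_{\ell^2}$ acts on $H_{\rm cm}$ as $-(\ell+1)$. Then (4) gives
$$\|\alpha_{\rm cm}\|^2\le\ell^2C_{\rm f}^2\le q^{1+o(1)}d^2 .$$

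Now take instead a good prime $\ell\ll\log q$. By (4), both $\|T_{\ell^2}\alpha_{\rm nc}\|$ and $\|T_{\ell^4}\alpha_{\rm nc}\|$ are at most $q^{1/2+o(1)}d$. The second relation in (1) gives the same bound for $\|\alpha_{\rm nc}\|$. Hence
$$\|\alpha\|^2\le q^{1+o(1)}d^2.\tag{5}$$

*Proof of 2.* Keep this $\ell$, and put $T=T_{\ell^2}$. Suppose that $C^2$ and $C\cdot(T\times T)C$ both vanish. Then $\|\alpha\|^2=C_{\rm f}^2>0$ and $\operatorname{tr}(T\alpha T\alpha^*)=(\deg T)^2\|\alpha\|^2$. This is impossible, since by Weil's bound $T$ has operator norm at most $3\ell-1<\deg T$.

Only finitely many points of $S$ have non-trivial stabilizer, and all stabilizers have order dividing $6q$. So $6qC$ descends to a Cartier divisor on $S/G$, and both intersection numbers lie in $\frac{|G|}{6q}\mathbf Z$. Now (2) and (5) give $q^2\le q^{1+o(1)}d^2$.

*Proof of 3.* Among the first $2A+1$ good primes that are $1$ modulo 12, two are congruent modulo $r$. Their product $m$ is $q^{o(1)}$. Multiplicities of effective divisors do not decrease under finite pullback or pushforward between smooth surfaces. So Lemma 1(c) gives $m_b((T_m\times T_m)C)\ge m_b(C)$ for $b\in\Sigma$. By Lemma 2 and (5),
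$$\sum_{b\in\Sigma}m_b(C)^2\le C\cdot(T_m\times T_m)C\le q^{1+o(1)}d^2 .$$

Thus part 3, with $\Sigma$ in place of $\Sigma^+$, holds for all non-special $G$-curves. By the triangle inequality it holds for their sums. Apply it to $(T_f\times1)C$ for $f\mid M$, which is such a sum and has degree $\psi(f)d$. Since $m_y(C)\le m_b((T_f\times1)C)$ for $y\in(T_f\times1)b$, part 3 follows. ∎

**Proof of Theorem C.** It suffices to bound the genus $g$ of $B=C^\nu/G$, where $C^\nu$ is the normalization of a non-special $G$-curve that contains no fibre. Let $t$ be the number of branch points of $C^\nu\to B$. Riemann–Hurwitz, applied to this map and to the two projections to $X$, gives
$$2g-2+t\ge\tfrac12(1/6-1/q)d .$$

At most $d/A$ points of $B$ are poles of order greater than $A$ of one of the two $j$-invariants. By Lemma 1(a), every other branch point comes from a branch of $C$ through $\Sigma$. So $t\le d/A+\sum_{b\in\Sigma/G}m_b(C)$. By Cauchy–Schwarz, Lemma 1(b) and Proposition 3, the last sum is at most $q^{-1/4+o(1)}d$. Hence $g\gg d\ge q^{1/2-o(1)}$. ∎

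For a finitely supported $G$-invariant function $\mu:S\to\mathbf Z_{\ge0}$, put
$$W_k(\mu)=\{F\in H^0(S,kL)^G:\ \operatorname{ord}_bF\ge k\mu(b)\text{ for all }b\},$$
where the order is that of $F$ as a section. From now on $k\to\infty$ through sufficiently divisible integers. In terms such as $o(k^2)$, everything except $k$ is fixed.

**Proposition 4 (zero estimate).** Let $\mu',\mu''$ be such functions with disjoint supports. Assume that:

- $\mu'$ is supported on $\Sigma^+$, and $\sum_b\mu'(b)^2\le q^{4+o(1)}$;
- $\mu''\le q^{o(1)}$, and its support consists of $q^{o(1)}$ free orbits that meet no small special $G$-curve.

Then
$$\dim W_k(\mu')-\dim W_k(\mu'+\mu'')\ge\frac{k^2}2\sum_{b\in S/G}\mu''(b)^2-o(k^2).$$

*Proof.* Put $\mu=\mu'+\mu''$ and $\|\mu\|^2=\sum\mu(b)^2\le q^{4+o(1)}$. Blow up the support of $\mu$, with exceptional curves $\mathcal E_b$, and put $Q=L-\sum\mu(b)\mathcal E_b$. On each component $Q^2>0$ and $Q\cdot L>0$, so $Q$ is big.

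Let $Q=P+Z$ be its Zariski decomposition [La, §2.3]. Thus $P$ is nef, $Z$ is effective, $P$ has degree zero on each component of $Z$, and $\operatorname{vol}Q=P^2\ge Q^2$. By uniqueness, $P$ and $Z$ are $G$-invariant.

Let $\bar Z$ be the pushforward of $Z$ to $S$, and write $P=L-\bar Z-\sum\nu_b\mathcal E_b$. Then $0\le\nu_b\le\mu(b)$, because either $P\cdot\mathcal E_b=0$ or $Z\cdot\mathcal E_b\ge0$. On each component of $S$ we have $\bar Z_{\rm f}=a\lambda_1+a'\lambda_2$ with $0\le a,a'\le1$. The inequality $P^2\ge Q^2$ gives
$$2n_0^2\sum_{\text{components}}\bigl(1-(1-a)(1-a')\bigr)+\|\alpha_{\bar Z}\|^2\le\|\mu\|^2 .$$
Hence $a,a'\le\|\mu\|^2/2n_0^2$ and $\|\alpha_{\bar Z}\|\le\|\mu\|$.

Let $C$ be a $G$-curve that is not both small and special. The degree of $P$ on its strict transform is at least
$$\Bigl(1-\frac{\|\mu\|^2}{2n_0^2}\Bigr)L\cdot C-\|\mu\|\,\|\alpha_C\|-\sum_b\mu(b)m_b(C).$$
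By Proposition 3 and Cauchy–Schwarz, this is at least $(1-q^{-1/4+o(1)})L\cdot C>0$.

So $\bar Z$ consists of small special curves and avoids the support of $\mu''$. For $b$ in that support we get $Z\cdot\mathcal E_b\le0$, hence $P\cdot\mathcal E_b>0$. Thus $\mathcal E_b$ is not in $Z$, and $P\cdot\mathcal E_b=\mu''(b)$. Riemann–Roch now gives
$$\operatorname{vol}\Bigl(Q+\sum\mu''(b)\mathcal E_b\Bigr)\ge\Bigl(P+\sum\mu''(b)\mathcal E_b\Bigr)^2=\operatorname{vol}Q+\sum_b\mu''(b)^2 .$$
Passing to the quotient by $G$ divides volumes by $|G|$, which proves the claim. ∎

## 4. The arithmetic argument

**Proposition 5.** Let $q>q_0$ be a prime power and let $[K:\mathbf Q]=D\le\Theta$. None of the following holds for non-CM curves $E_1,E_2$ over $K$ with $\sigma(E_i)\le\Theta$.

- **(I)** $E_1[q]\simeq E_2[q]$, and $E_1,E_2$ are not isogenous over $\bar K$.
- **(II)** $q=p$, $E_1=E_2$, and the image on $E_1[p]$ normalizes a Cartan subgroup.
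- **(III)** $q=p$, $E_1=E_2$, and the image on $E_1[p]$ lies in a Borel subgroup.

Suppose that one of them holds. Order the curves so that $h:=h(j(E_1))\ge h(j(E_2))$.

### 4.1. A lower bound for the height

We use the period theorem [GR1, Théorème 1.2]. Let $(B,\mathcal L)$ be a polarized abelian variety of dimension $g$ over a number field $K'$. Let $\omega$ be a period, for some complex embedding, that is tangent to no proper abelian subvariety. Then, with $h_F$ the stable Faltings height,
$$(\deg_{\mathcal L}B)^{1/g}\le50g^{2g+6}[K':\mathbf Q]\,\|\omega\|_{\mathcal L}^2\max(1,h_F(B),\log\deg_{\mathcal L}B).$$

Put $B_0=E_1^2\times E_2^2$ in case (I), and $B_0=E_1^2$ otherwise. Let $\omega=(\omega_i)$ be formed from a reduced basis of each period lattice. Our assumptions on the curves ensure that $\omega$ is tangent to no proper abelian subvariety.

Let $Y=\max\|\omega_i\|^2$, computed with the principal polarizations. Give the $i$-th factor of $B_0$ the polarization of degree $\lceil Y/\|\omega_i\|^2\rceil$. The product of the two squared norms in a reduced basis lies between 1 and $4/3$. So for this polarization $(\deg B_0)^{1/g}\asymp Y\asymp\|\omega\|^2$. Also $Y\ll D(h+1)$.

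In case (II), let $K'$ be the extension of degree at most 2 over which the image lies in the Cartan subgroup. Otherwise let $K'=K$. The Galois group of $K'$ acts on $B_0[q]$ through a ring with at most $q^4$, $q^2$, $q^3$ elements in the three cases. The same numbers bound the order of the Galois submodule $V$ generated by the point $\omega/q$.

Put $B=B_0/V$. Multiplication by $q$ induces an isogeny $B\to B_0$ of degree $q^{2g}/|V|$, under which $\omega$ comes from a period of $B$. Pull back the polarization. Since $h_F(B)\le O(h+\log q)$, the period theorem gives
$$(q^{2g}/|V|)^{1/g}\ll D(h+\log q).$$
Therefore
$$h\gg q/\Theta\ \text{ in cases (I) and (II)},\qquad h\gg\sqrt q/\Theta\ \text{ in case (III)}.\tag{6}$$

### 4.2. Two lemmas

Sums $\sum_w$ run over the places of a number field over which all the objects involved are defined. Absolute values extend the usual ones on $\mathbf Q$. Each term is weighted by its local degree divided by the global degree.

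Let $z$ be a non-cuspidal algebraic point of $X(N)$, with $N\ge3$. Put $j_0=j(z)$, and let $e\in\{1,2,3\}$ be the ramification index of $j$ at $z$. A *branch* at $z$ is a formal parametrization $z(u)$ with $j(z(u))=j_0+u^e$. Put $\delta_w=\min(1,|j_0|_w,|j_0-1728|_w)$ if $e=1$, and $\delta_w=1$ otherwise.

**Lemma 6.** A branch converges on $|u|_w<r_w$, where $r_w=\delta_w$ for infinite $w$, and $r_w=|6N|_w^{C_0}\delta_w$ for finite $w$, with $C_0$ absolute. In particular,
$$\sum_w\log r_w^{-1}\ll h(j_0)+\log N .$$
If $e>1$ and $w\nmid6N$ is finite, the branch is fixed by inertia at $w$.

*Proof.* The group $\mathrm{GL}_2(\mathbf Z/N)$ permutes the branches over $j_0$ transitively, so it suffices to construct one. At infinite places, use the monodromy theorem.

Let $w$ be finite, and let $\mathcal O$ be the ring of integers of $\mathbf C_w$. If $|j_0|_w>1$, the Tate parameter is $t_0(1+\varepsilon(u))$ with $\varepsilon\in u\mathcal O[[u]]$. Its $N$-th root converges for $|u|_w<|N|_w^2$.

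If $|j_0|_w\le1$, choose a Weierstrass equation over $\mathcal O$ with discriminant 1. Deform its invariants by solving
$$c_4(u)^3=j_0+u^e,\qquad c_6(u)^2=j_0-1728+u^e .$$
Each solution is either $u$ or a binomial series. Keep $a_1,a_2,a_3$ fixed and solve for $a_4,a_6$; this introduces only bounded powers of 6 as denominators.

Take $\rho$ with $|\rho|_w=r_w$, and let $I$ be the ideal generated by $u/\rho$ in $\mathcal O[[u/\rho]]$. For $C_0$ large we obtain an elliptic curve over this ring that is constant modulo $N^2I$. By Hensel's lemma, a constant $N$-torsion point lifts to a point whose $N$-th multiple lies in the formal group $\hat E(N^2I)$. The series $N^{-2}[N](NT)=T+\cdots$ has integral coefficients, so $[N]$ maps $\hat E(NI)$ onto $\hat E(N^2I)$. We can therefore correct the lift to an $N$-torsion point. Thus a level structure extends over the disc.

If $e>1$ and $w\nmid6N$, the whole construction takes place over an unramified extension. ∎

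At a cusp of $X$, a *branch* means a parametrization by the Tate curve with parameter $u^q$. It converges on $|u|_w<1$ at every place, and it is fixed by inertia at finite $w\nmid q$.

Let $W$ be a vector space with a chosen basis. Use the sup norm at finite places and the Euclidean norm at infinite places. For a non-zero linear form $\theta$ on a subspace, put $H(\theta)=\sum_w\log\|\theta\|_w$, using operator norms.

**Lemma 7.** Let $\kappa_i$ be independent forms on $W$ with common kernel $W'$. Let $\theta_j$ be forms whose restrictions to $W'$ are independent. Then
$$\sum_iH(\kappa_i)+\sum_jH(\theta_j|_{W'})\ge0 .$$

*Proof.* The wedge product of all these forms is non-zero, so its height is non-negative by the product formula. At each place we may replace $\theta_j$ by a norm-preserving extension of $\theta_j|_{W'}$ without changing the wedge product. Now apply Hadamard's inequality. ∎

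### 4.3. Reduction to the singular points

Choose $x=(x_1,x_2)\in S$ over $(E_1,E_2)$, with level structures corresponding under a map $\phi$. In case (I), $\phi$ is the given isomorphism. In case (II), it is an element of trace zero in the Cartan subgroup, which Galois conjugates to $\pm\phi$. In case (III), it is the identity. In all cases the Galois group of $K$ preserves the orbit $xG$. Lift $x_i$ to $\tilde x_i\in X(qM)$.

The primes counted by $n(E_1)$ have weight at least $h/\Theta-1$. Discard those dividing $6qM$, which have weight $O(\log q)$. Discard also those with $\operatorname{ord}_vj(E_i)<-A$ for some $i$, which have weight at most $2h/A$. By (6), there remains a set $\mathcal S$ of primes of a single type $e\in\{2,3,\infty\}$ with
$$\sum_{w\mid v\in\mathcal S}\log|\varpi_v|_w^{-1}\ge\frac h{5\Theta},\tag{7}$$
where $\varpi_v$ is a uniformizer of $K_v$.

**Lemma 8.** For each $w\mid v\in\mathcal S$ there are a point $(z_1,z_2)\in\Sigma_e$ and branches with $x_i=z_i(u_i)$. Here $|u_i|_w\le|\varpi_v|_w^{1/3}$ if $e=2,3$, and $|u_i|_w\le|\varpi_v|_w^{1/q}$ if $e=\infty$. For $e=2,3$ the branches lift to $X(qM)$, with $\tilde x_i=\tilde z_i(u_i)$.

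*Proof.* Suppose that $j(E_i)$ reduces to $0$, $1728$ or $\infty$. The covering group is transitive on fibres, so $x_i=z_i(u_i)$ for a branch at a ramification point $z_i$. Here $u_i$ is a cube root of $j(E_i)$, a square root of $j(E_i)-1728$, or a $q$-th root of the Tate parameter. In the first two cases the same argument applies to $\tilde x_i$.

Let $\iota$ be an inertia element lifting a generator of tame inertia. It fixes the branch and multiplies $u_i$ by a root of unity. Hence $\iota x_i=x_i\gamma_i$, where $\gamma_i$ is the element of the stabilizer of $z_i$ that multiplies $u$ by this root of unity.

This applies to $i=1$, and $\gamma_1\ne1$ by the choice of $\mathcal S$. The $x_i$ have trivial stabilizers and $\iota$ preserves $xG$, so $\iota x_2=x_2\gamma_1\ne x_2$. Therefore no quadratic twist of $E_2$ has good reduction at $v$. So the above applies to $i=2$ as well, with $\gamma_2=\gamma_1$.

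For $e=2,3$ we conclude by Lemma 1(a). For $e=\infty$, that lemma shows that both $z_i$ are cusps. Then $\iota u_i=\zeta^{a_i}u_i$ with $a_i=-\operatorname{ord}_vj(E_i)\le A$, so $(z_1,z_2)\in\Sigma_\infty$. ∎

### 4.4. The auxiliary functions in cases (I) and (II)

For a cyclic subgroup $c\subset(\mathbf Z/M)^2$, let $\pi_c:X(qM)\to X$ be the map "quotient by $c$". It is étale away from the cusps. Put
$$\Pi_c=\pi_c\times\pi_0,\qquad x_c=\Pi_c(\tilde x_1,\tilde x_2).$$
If $e=2,3$ we use all $c$, and $m=|c|$ ranges over the divisors of $M$. If $e=\infty$ we use only $c=0$ and $m=1$. Since $E_1$ has no CM, the $x_c$ lie in distinct free orbits outside $\Sigma^+$.

*No $x_c$ lies on a small special $G$-curve.* This is clear in case (I). In case (II), an irreducible special curve through $x_c$ lies over $\Phi_m=0$. Along it, the second level structure differs from the one transported by the $m$-isogeny by a constant $\eta\in G$. We have $\eta\ne1$ because $\phi$ is not scalar. The stabilizer of the curve centralizes $\eta$, so it has order at most $2(p+1)$. Its orbit therefore has $d\gg p^2$.

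Define $\mu'$ as follows, with value zero elsewhere:
$$\mu'(y)=\max\{\lceil\xi f^{-1/3}\rceil:\ f\mid M,\ y\in(T_f\times1)\Sigma_e\}\quad\text{if }e=2,3,$$
$$\mu'=q\xi\ \text{ on }\Sigma_\infty\quad\text{if }e=\infty .$$
By Lemma 1(b), $\sum\mu'(y)^2\le q^{4+o(1)}$. Put $W=W_k(0)$ and $W'=W_k(\mu')$.

The module $\bigoplus_kW_k(0)$ is finitely generated over $\bigoplus_kH^0(\mathbf P^1\times\mathbf P^1,\mathcal O(k,k))$. So $W$ has a basis consisting of fixed generators multiplied by monomials in the two $j$-functions. With this basis, for $F\in W$ viewed as a function,
$$|F(y_1,y_2)|_w\le c_w(k)\|F\|_w\prod_{i=1}^2\max(1,|j(y_i)|_w)^k,\qquad\sum_w\log c_w(k)=o(k).\tag{8}$$
By Tate and complex uniformization we also have
$$\log^+|j\circ\pi_c|_w\le M\log^+|j|_w+O(M),\tag{9}$$
with no error term at finite places.

**The equations of $W'$.** We claim that $W'$ is cut out by independent forms of total height at most $k^3\mathcal H+o(k^3)$, where
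$$\mathcal H\ll\xi^3q\log q\prod_{\ell\mid M}\Bigl(2+\frac1\ell\Bigr)\quad(e=2,3),\qquad\mathcal H\ll A^5q\,\xi^2\log\xi\quad(e=\infty).\tag{10}$$

Let $e=2,3$. Lift one point from each of the $O(q)$ orbits of $\Sigma_e$ to $X(qM)^2$, and expand each $F\circ\Pi_c$ along branches there. For $|c|=f$, the equations are the coefficients of total degree less than $k\lceil\xi f^{-1/3}\rceil$. There are $O(k^2\xi^2f^{-2/3})$ of them. By Cauchy's inequality, Lemma 6, (8) and (9), each has height $O(k\xi f^{-1/3}\log q)+o(k)$. Since $\sum_{f\mid M}\psi(f)/f=\prod_{\ell\mid M}(2+1/\ell)$, the first bound follows.

Let $e=\infty$. At one point of each orbit, expand $F\,\Delta(u_1^q)^k\Delta(u_2^q)^k$ as a power series, where $\Delta$ is the modular discriminant. The equations are the coefficients of total degree less than $kq\xi$. As in [Ca, Proposition 2.4], only monomials $u_1^{n_1}u_2^{n_2}$ with $a_1n_1+a_2n_2\equiv0\pmod q$ occur. So there are at most $Aq(k\xi)^2$ equations for each orbit.

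At finite places the coefficients are bounded by $c_w(k)\|F\|_w$. At infinite places, apply Cauchy's inequality on $|u_i|=\exp(-2\pi/(q\xi))$, where $|\Delta|$ and $|j\Delta|$ are $O(\xi^{12})$. So each equation has height $O(k\log\xi)+o(k)$. This proves (10).

**The jets at $x_c$.** Expand $F\circ\Pi_c$ along the branches at $(\tilde x_1,\tilde x_2)$. Let $\theta$ be a coefficient of total degree less than $ks$ that is non-zero on $W'$. We claim that, with $C_1$ absolute,
$$H(\theta|_{W'})\le k\Bigl(C_1(M+s)h-\sum_{w\mid v\in\mathcal S}g(c,w)\log|\varpi_v|_w^{-1}\Bigr)+o(k).\tag{11}$$
Here $g(c,w)=\frac13\mu'(\Pi_c(\tilde z_1,\tilde z_2))$ for $e=2,3$, with $\tilde z_i$ as in Lemma 8, and $g(0,w)=\xi$ for $e=\infty$.

The first term comes from Cauchy's inequality on the discs of Lemma 6, together with (8), (9) and $h\gg\log q$.

For the second term, let $w\mid v\in\mathcal S$. On the disc about $\tilde x_i$, the branch is obtained from the branch of Lemma 8 by extracting a root with a binomial series. So it stays on the circle $|u|_w=|u_i|_w$ of the latter branch. Consider the expansion of $F\in W'$ along the branches of Lemma 8, multiplied by the powers of $\Delta$ if $e=\infty$. It is bounded by $c_w(k)\|F\|_w$ on the unit bidisc, and it vanishes to the order prescribed by $\mu'$. The Schwarz lemma therefore improves (8) by the factor $|\varpi_v|_w^{kg(c,w)}$ on our discs. This proves (11).

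### 4.5. Resonance

For $m\mid M$ put
$$\beta(m)=\prod_{\ell\mid m}\frac{2+(\ell-1)\ell^{-1/3}}{\ell+1}\ \ge\ m^{-1/3}.$$
We claim that, for every $m$ in use and every $w\mid v\in\mathcal S$,
$$\sum_{|c|=m}g(c,w)\ge\tfrac13\,\xi\,\psi(m)\beta(m).\tag{12}$$

This is trivial for $e=\infty$. For $e=2,3$, the elliptic curve at $\tilde z_1$ has endomorphism ring $R=\mathbf Z[i]$ or $\mathbf Z[e^{2\pi i/3}]$. Each $\ell\mid M$ splits in $R$, so exactly two of the $\ell+1$ subgroups of order $\ell$ are $R$-stable.

Write $c=c'\oplus c''$, where $c'$ is the sum of the $R$-stable primary parts. Since $R$ is principal, $c'$ is the kernel of an endomorphism. This endomorphism commutes with the automorphisms of the curve, so $\pi_{c'}\tilde z_1$ has the same stabilizer as $z_1$. Thus $(\pi_{c'}\tilde z_1,z_2)\in\Sigma_e$, and hence
$$\mu'(\Pi_c(\tilde z_1,\tilde z_2))\ge\xi|c''|^{-1/3}.$$
Summing over $c$ gives (12).

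Now put
$$s_m=\Bigl\lfloor\frac{\xi\beta(m)}{45C_1\Theta}\Bigr\rfloor\ge M,$$
and let $\mu''$ equal $s_{|c|}$ on the orbit of $x_c$. By (7) and (12), the right side of (11) with $s=s_m$, averaged over the $c$ of order $m$, is at most $-C_1ks_mh+o(k)$.

At $x_c$ there are $\frac12k^2s_{|c|}^2+O(k)$ coefficients of total degree less than $ks_{|c|}$. By Proposition 4, all of these coefficients, for all $c$ together, are independent on $W'$ after we discard $o(k^2)$ of them. Discarding them changes the sum of the bounds (11) by $o(k^3)$. Apply Lemma 7, divide by $k^3$, and let $k\to\infty$. We obtain
$$h\,\frac{\xi^3}{\Theta^3}\sum_m\psi(m)\beta(m)^3\ll\mathcal H.\tag{13}$$

If $e=\infty$, then (6), (10) and (13) give $\xi/\log\xi\ll\Theta^9$. This is false for large $q$.

If $e=2,3$, note that for $\ell\ge13$,
$$1+(\ell+1)\beta(\ell)^3=1+\frac{\ell+1}\ell\Bigl(1+\frac{2(\ell^{1/3}-1)}{\ell+1}\Bigr)^3\ge2+\frac1\ell+3\ell^{-2/3}\ge\Bigl(2+\frac1\ell\Bigr)(1+\ell^{-2/3}).$$
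So (6), (10) and (13) give
$$\prod_{\ell\mid M}(1+\ell^{-2/3})\ll\Theta^4\log q .$$
The logarithm of the left side is $\gg(\log q)^{3/10}/\log\log q$. The logarithm of the right side is $O((\log q)^{1/4})$. This contradiction excludes cases (I) and (II).

### 4.6. Case (III)

This case is a one-variable version of the argument, and it needs no translates. Galois preserves $x_1\mathcal B$ for a Borel subgroup $\mathcal B\subset G$. Take $W=H^0(X,k\lambda)^{\mathcal B}$, the space of sections of a divisor of degree $k(p+1)$ on $X/\mathcal B=X_0(p)$. Choose its basis as in (8).

In Lemma 8, the element $\gamma_1$ now lies in $\mathcal B$. It generates the stabilizer of $z_1$, which has prime order. So $z_1$ maps to one of the at most two points of $X_0(p)$ that are unramified over $J_e$, where $J_\infty=\infty$.

Let $W'$ consist of the sections vanishing to order $k\xi$ at those points of $X_0(p)$. As in the proof of (10), this imposes at most $2k\xi$ equations, each of height $O(k\xi\log q)+o(k)$.

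Since $2\xi+s_1<p$, Riemann–Roch shows that the first $ks_1$ coefficients at $x_1$ are independent on $W'$ for large $k$. They satisfy (11) with $g=\xi$, by the same proof. Lemma 7 gives $s_1^2h\ll\xi^2\log q$, that is, $h\ll\Theta^2\log q$. This contradicts (6) and completes the proof of Proposition 5. ∎

## 5. Proofs of the main results

**Proof of Theorem B.** Take $q=p$, so that $D\sigma(E)\le\Theta$. Suppose the image does not contain $\mathrm{SL}_2(\mathbf F_p)$. By Dickson's classification, either case (II) or (III) holds, or the projective image is $A_4$, $S_4$ or $A_5$. Proposition 5 excludes the first two possibilities.

The curve is semistable over a $p$-adic field of ramification index at most $6D$. By [Se, §§1.11–1.12], the projective image of inertia then contains an element of order at least $(p-1)/(6D)>5$. This excludes the last possibility. ∎

**Proof of Theorem A.** Suppose that $E_1,E_2$ are not $K$-isogenous. It suffices to bound every prime power $q\mid N$ in terms of $D$ and $\sigma$.

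*Neither curve has CM, and they are not isogenous over $\bar K$.* Proposition 5 gives
$$q\le\max\bigl(q_0,\exp(\log^4(D\sigma))\bigr).$$

*Both curves have CM.* Their stable Faltings heights are bounded in terms of $D$. Let $B$ be the quotient of $E_1\times E_2$ by the graph of the isomorphism on $q$-torsion. By the isogeny theorem [GR2, Théorème 1.4], there is a $K$-isogeny $B\to E_1\times E_2$ whose degree is bounded in terms of $D$ and these heights. Its composite with the quotient map is a diagonal endomorphism that kills the graph, so it kills all the $q$-torsion. Hence the isogeny has degree at least $q^2$, and $q$ is bounded.

*The remaining cases.* We may assume that $E_1$ has no CM. If $E_2$ has CM, a subgroup $H$ of index at most 2 in $\mathrm{Gal}(\bar K/K)$ acts on $E_1[q]$ through an abelian group. Otherwise $E_2$ is $K$-isogenous to the twist of $E_1$ by a non-trivial quadratic character, with kernel $H$. Then twice the trace on $E_1[q]$ vanishes outside $H$.

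For $p$ large in terms of $D$ and $\sigma$, Theorem B shows that the image of $H$ contains the perfect group $\mathrm{SL}_2(\mathbf F_p)$. This rules out both alternatives.

For each of the finitely many remaining $p$, the $p$-adic image of a non-CM curve over a field of degree at most $2D$ has index bounded in terms of $D$ and $p$ [CT, Theorem 1.1]. So the image of $H$ contains $1+p^r\mathrm M_2(\mathbf Z_p)$ with $r$ bounded. The first alternative then forces $q\mid p^{2r}$, and the second forces $q\mid2p^r$. ∎

**Proof of the Corollary.** We show that the height conjecture bounds $\sigma(E)$ over $K$. Fix a finite set $\mathcal P$ of primes, containing those above 6, such that the ring of $\mathcal P$-integers is principal.

A curve with $j\ne0,1728$ has a quadratic twist $y^2=x^3+ax+b$ over this ring such that no $v\notin\mathcal P$ has both $\operatorname{ord}_va\ge2$ and $\operatorname{ord}_vb\ge3$. Let $v\notin\mathcal P$ divide the discriminant. If $v\nmid a$, it has type $\infty$. Otherwise $v\mid b$, and $v$ has type 3 if $\operatorname{ord}_vb=1$, and type 2 if not.

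Conductor exponents are at most 2 outside $\mathcal P$ and are bounded on $\mathcal P$. So this twist has $\log\mathrm N\mathfrak f\le2D\,n(E)+O_K(1)$, and the height conjecture bounds $\sigma(E)$. Now apply Theorems A and B. For Serre's conjecture, note also that the determinant is surjective when $p$ is unramified in $K$. ∎
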